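\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\BGa}[1]{\mathrm{B}\Gamma^{\mathrm{PL}}_{#1}}
\newcommand{\oBG}[1]{\overline{\mathrm{B}\Gamma}^{\mathrm{PL}}_{#1}}
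\newcommand{\oBP}[1]{\overline{\mathrm{B}P}_{#1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\hofib}{hofib}
\DeclareMathOperator{\inte}{int}

\title[PL foliations and pseudoisotopies]{PL foliations in all codimensions and pseudoisotopies of discs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{57R32, 57Q60, 58D05, 57R52, 20J06}
\keywords{Haefliger classifying spaces, PL homeomorphisms, simplicity of groups, pseudoisotopy}

\begin{document}

\begin{abstract}
The PL version of the Haefliger--Thurston conjecture says that the classifying space of PL Haefliger structures of codimension $n$ with trivialized normal bundle is $2n$-connected. We prove that it is true for $n\le 3$ and false for every $n\geq 4$. The connectivity is exactly $3n-1$ for $n\le 3$ and exactly $n+1$ for $n\ge 6$. The obstruction comes from smooth pseudoisotopies of the $(n-1)$-disc. We deduce that the identity component of the group of PL homeomorphisms is simple in every dimension other than $4$ and $5$, and that for the $4$-disc its abelianization is the smooth mapping class group.
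\end{abstract}

\maketitle

\section{Introduction}

Foliations of codimension $n$ and class $C^r$ are studied through Haefliger's classifying space $\B\Gamma_n^r$ (\cite{Hae}). Their normal bundles are recorded by a map to $\B\mathrm{GL}_n(\R)$, and the homotopy fiber of this map carries the obstructions to integrability. Haefliger and Thurston expected this fiber to be $2n$-connected. In the smooth case Thurston showed that it is $(n+1)$-connected (\cite{Th}), and the Godbillon--Vey class shows that $2n$ would be best possible.

We study the piecewise linear version of this problem. Let $\Gamma_n^{\PL}$ be the groupoid of germs of orientation preserving PL homeomorphisms of $\R^n$. The normal microbundle is classified by a map
\[
\nu\colon \BGa n\to \B\PL^+(\R^n),
\]
whose homotopy fiber we denote by $\oBG n$. The following is the form of the conjecture considered by Nariman (\cite{N1}, see also \cite{NY}).

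\begin{conj}[PL Haefliger--Thurston]\label{HT}
The space $\oBG n$ is $2n$-connected.
\end{conj}

An argument of Haefliger shows that $\oBG n$ is $n$-connected (see \cite[Section 1]{N1}). Greenberg (\cite{Gr87}) identified $\oBG1$ with the join $\B\R^\delta\star\B\R^\delta$, which is $2$-connected and has $\pi_3\cong\R\otimes\R$. Nariman (\cite{N1}) proved the conjecture for $n=2$, and asked whether there is a discrete Godbillon--Vey class detecting $H_5(\oBG2)$. For $n\geq 3$, to our knowledge, even $(n+1)$-connectivity has remained open.

We decide the conjecture in every codimension. Let $C(D^m)$ be the group of \emph{smooth} pseudoisotopies of the disc, that is, the diffeomorphisms of $D^m\times I$ fixing $D^m\times 0\cup\partial D^m\times I$.

\begin{thm}\label{main}
Conjecture \ref{HT} holds if and only if $n\le 3$. More precisely:
\begin{enumerate}
\item If $n\le 3$, then $\oBG n$ is $(3n-1)$-connected and $\pi_{3n}(\oBG n)\otimes\Q\neq0$.
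\item If $n\geq4$, then $\pi_{n+1}(\oBG n)\cong\pi_0C(D^{n-1})$, and $\pi_{n+2}(\oBG n)$ surjects onto the nonzero group $\pi_1C(D^{n-1})$.
\end{enumerate}
In particular, for $n\geq6$ the space $\oBG n$ is $(n+1)$-connected and not $(n+2)$-connected.
\end{thm}

The case $n=1$ is Greenberg's. The space $\oBG2$ is $5$-connected, so Nariman's question has a negative answer, and the first nontrivial class is in degree $6$. The nonvanishing of $\pi_1C(D^{n-1})$ for $n=4,5$ is due to Watanabe (\cite{Wa}) and Botvinnik--Watanabe (\cite{BoW}).

For $n=4,5$ the connectivity is $n$ or $n+1$, and the theorem reduces the choice to a problem in smooth topology that we do not solve here. By Hatcher's theorem (\cite{Hat}) we have $C(D^3)\simeq\Diff_\partial(D^4)$, and $\pi_0C(D^4)$ surjects onto $\pi_0\Diff_\partial(D^4)\cong\pi_0\Diff^+(S^4)$ because $\Theta_5=0$. Gabai, Gay and Hartman have announced that this last group is nontrivial (\cite[Theorem 0.11]{GGH}; see also \cite{KPT}). Granting this, the connectivity is exactly $n$ for $n=4,5$. None of our proofs uses that result.

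The conjecture fails because the normal microbundle of a PL foliation always contains a disc bundle, which is not true of PL microbundles in general (\cite{Br}). Let $j\colon\B\PL^+(S^{n-1})\to\B\PL^+(\R^n)$ be the map given by the open cone.

\begin{thm}\label{lift}
For $n\geq 2$ there is an $(n+2)$-connected map
\[
\lambda\colon\BGa n\to\B\PL^+(S^{n-1})
\]
with $j\circ\lambda\simeq\nu$. It is $(n+4)$-connected if $n\neq5,6$, and it is $3n$-connected if $n\le3$.
\end{thm}

\subsection{Applications}
For a compact PL manifold $M$, let $\PL(M,\partial)$ be the simplicial group of PL homeomorphisms that are the identity near the boundary. Let $\PL_0(M,\partial)$ be its identity component. A superscript $\delta$ denotes the underlying discrete group. For connected $M$, Epstein (\cite{Ep}) proved that the commutator subgroup of $\PL_0^\delta(M,\partial)$ is simple. He asked whether the whole group is generated by his glide homeomorphisms, which is equivalent to asking whether it is simple. This was known in dimension $1$ (\cite{Ep}) and for oriented surfaces (\cite{N1}).

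\begin{thm}\label{simple}
Let $M$ be a compact connected PL manifold of dimension $n\geq 2$. If $n\neq4,5$, then $\PL^\delta_0(M,\partial)$ is simple. For every $n\geq 2$,
\[
H_1(\PL^\delta(D^n,\partial);\Z)\cong\pi_0C(D^{n-1}).
\]
In particular, the abelianization of $\PL^\delta(D^4,\partial)$ is $\pi_0\Diff_\partial(D^4)$.
\end{thm}

So an exotic diffeomorphism of $S^4$ gives a negative answer to Epstein's question for $D^4$ and $D^5$. We also obtain the sharp range in which the homology of the discrete group agrees with that of the simplicial group in low dimensions.

\begin{thm}\label{homology}
If $M$ is a compact PL manifold of dimension $n=2$ or $3$, then
\[
H_i(\B\PL^\delta(M,\partial);\Z)\to H_i(\B\PL(M,\partial);\Z)
\]
is an isomorphism for $i<2n$ and a surjection for $i=2n$. For $M=D^n$ it is not injective in degree $2n$. If $n\geq4$, then $H_2(\PL^\delta(D^n,\partial);\Z)\neq0$.
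\end{thm}

\section{PL foliations and their cones}

The proof has three steps. We first replace PL germs by maps that commute with dilations, using the ``center kills'' argument from the theory of scissors congruences (see \cite{Du}). We then prove a Mather--Thurston theorem for such maps, by the method of Segal and McDuff (\cite{Se,Mc}). These two steps give a pushout description of $\BGa n$, which for $n=2$ is the model of Greenberg (\cite{Gr92}) used in \cite{N1}. Finally we observe that the linear terms in this pushout cancel, which doubles the range of connectivity.

Throughout, $n\geq2$ and $d=n-1$. Until Section \ref{discrete}, manifolds are oriented and codimension zero embeddings preserve orientation, unless we say otherwise. We write $\Emb$ for the simplicial set of PL embeddings. We use freely the uniqueness of regular neighborhoods and collars, the Alexander trick, and isotopy extension for families (\cite{Hu,KL}). We also use the following three results.

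\begin{enumerate}
\item[(A)] (\cite[Theorem A.3.1]{Lu}) Given a diagram of open subsets of a space, suppose that for each point the indices containing it span a subcategory with contractible nerve. Then the homotopy colimit of the diagram is weakly equivalent to the space. We apply this to realizations of simplicial sets of embeddings, with open sets defined by the position of the image of a compact set. By subdivision, these open sets are equivalent to the corresponding simplicial subsets.
\item[(B)] (\cite{MS}) If a diagram of spaces takes all morphisms to homology equivalences, then each of its values maps by a homology equivalence to the homotopy fiber of the projection from the homotopy colimit to the nerve.
\item[(C)] (\cite[Section 5]{N2}) For a compact PL $m$-manifold $M$, the homotopy fiber of $\B\PL^\delta(M,\partial)\to\B\PL(M,\partial)$ is homology equivalent to the space of sections, relative to $\partial M$, of a fibration over $M$ with fiber $\oBG m$.
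\end{enumerate}

\subsection{A conical model for $\BGa n$}

A map between cones is \emph{conical} if it is PL and commutes with positive dilations. Let $\cK$ be the category whose objects are $\R^n$ and the closed half-space $\bH^n$, and whose morphisms are the conical embeddings. Let $P_n$ be the automorphism group of $\R^n$ in $\cK$.

Let $\cB$ be the discrete category of PL embeddings between manifolds, possibly with boundary, whose interior is PL homeomorphic to $\R^n$. Passing to interiors identifies $\B\cB$ with the classifying space of the discrete monoid of self-embeddings of $\R^n$. By Segal's theorem (\cite{Se}; see \cite{Mo} for general \'etale groupoids) this is $\BGa n$. The map $\nu$ is induced by the inclusion of this monoid in $\Emb(\R^n,\R^n)\simeq\PL^+(\R^n)$.

\begin{thm}\label{cone}
The inclusion $\B\cK\to\B\cB$ is an integral homology equivalence.
\end{thm}

For a polyhedron $D$, let $C_k(D)$ be the group of PL $k$-chains, that is, the colimit of the simplicial chain groups over all triangulations. A \emph{$k$-model} is a manifold $E=\R^k\times C$, with either orientation, where $C$ is $\R^{n-k}$ or $\bH^{n-k}$. A morphism of $k$-models is an embedding
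\[
(x,y)\mapsto(Ax+b+\phi(y),\psi(y)),
\]
where $A\in\mathrm{GL}_k(\R)$, $b\in\R^k$, and $\phi$ and $\psi$ are conical. A simplicial embedding has this form near the interior of each $k$-simplex. The $k$-models form a subcategory $\cM_k$ of $\cB$, and $\cM_0$ is equivalent to $\cK$. The group $C_k(\R^k)$ of chains in $\R^k\times0$ is a local system on $\cM_k$.

\begin{lem}\label{morita}
The map $H_*(\cM_k;C_k(\R^k))\to H_*(\cB;C_k)$ is an isomorphism.
\end{lem}

\begin{proof}
Let $A_{p,q}$ be the abelian group generated by the symbols
\[
(\tau;\ E_0\to\dots\to E_p\dashrightarrow D_0\to\dots\to D_q).
\]
Here $\tau$ is an oriented $k$-simplex in $\R^k\subset E_0$, and the two strings lie in $\cM_k$ and $\cB$. The dashed arrow is a PL embedding of a compact polyhedron which is a neighborhood in $E_p$ of the interior of the image of $\tau$. We impose the relations given by subdividing $\tau$, reversing its orientation, and shrinking the neighborhood. The face maps make $A_{*,*}$ a double complex. Forgetting one string or the other augments it to the standard complexes for the two homology groups. We show that both augmented complexes are exact.

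Fix the string $E_\bullet$ and consider a cycle. It involves finitely many symbols. After subdivision it is a sum of cycles in each of which all the symbols have the same $\tau$, and all the dashed arrows are defined on the star of $\tau$ in a triangulation of $E_p$. This star is a ball, hence an object of $\cB$. Inserting it before $D_0$ exhibits the cycle as a boundary.

Now fix $D_\bullet$. In the same way we may assume that all the simplices in a cycle have the same image, which is a simplex of a triangulation of $D_0$ for which the dashed arrows are simplicial. Near the interior of this simplex, $D_0$ is isomorphic to a $k$-model $E$, and each dashed arrow factors through a unique morphism $E_p\to E$. Inserting $E$ after $E_p$ exhibits the cycle as a boundary.

Finally, $(\tau;E_0\to\dots\to E_p)$ lifts to $\sum_i(\tau;E_0\to\dots\to E_i\dashrightarrow E_i\to\dots\to E_p)$. So the resulting isomorphism is the one induced by the inclusion.
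\end{proof}

\begin{lem}\label{kills}
If $k\geq1$, then $H_*(\cM_k;C_k(\R^k))=0$.
\end{lem}

\begin{proof}
Let $\delta$ denote dilation of $\R^k$ by $2$. Call a $\Z[\delta]$-module \emph{positive} if it is a $\Q$-vector space in which each element is killed by a product of operators $\delta-2^i$ with $i\geq1$. This class is closed under sums, kernels, cokernels and extensions.

We claim that $H_*(V;C_k(V))$ is positive, where $V=\R^k$ is a discrete group acting by translations. Consider the exact sequence
\[
0\to C_k(V)\to\dots\to C_1(V)\to\widetilde C_0(V)\to0,
\]
where $\widetilde C_0$ is the augmentation kernel. The group $H_i(V;\widetilde C_0(V))=\bigwedge^{i+1}_\Z V$ is positive. For $1\le l<k$, the module $C_l(V)$ is the sum of the $C_l(V')$ over the affine $l$-planes $V'$. By Shapiro's lemma, $H_*(V;C_l(V))$ is the sum of the $H_*(V';C_l(V'))$ over the linear $l$-planes. The claim follows by induction on $k$.

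Sending a morphism to $\psi$ makes $\cM_k$ a fibered category over the category of unoriented cones $C$. The cartesian arrows include the maps $\mathrm{id}\times\psi$. The fiber over $C$ is equivalent to the group $(V\oplus\Phi)\rtimes\mathrm{GL}_k^+(\R)$, where $\Phi$ is the vector space of conical maps $C\to V$. Since $\Phi$ acts trivially on $C_k(V)$, the group
\[
H_*(V\oplus\Phi;C_k(V))=H_*(V;C_k(V))\otimes{\textstyle\bigwedge^*_\Z}\Phi
\]
is positive. So $\delta-1$ is invertible on it. But $\delta$ is central in $\mathrm{GL}_k^+(\R)$, so it acts as the identity on the homology of that group with any coefficients. Hence every fiber has vanishing homology with coefficients in $C_k(V)$, and so does $\cM_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
The objects of $\cB$ are contractible, so $C_*$ is a resolution of the constant functor $\Z$. This gives a spectral sequence with $E^1_{k,q}=H_q(\cB;C_k)$ converging to $H_*(\B\cB)$. By the two lemmas only the column $k=0$ is nonzero, and this column is $H_*(\B\cK)$.
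\end{proof}

\subsection{A Mather--Thurston theorem for conical homeomorphisms}

A \emph{conical $d$-manifold} is a Hausdorff manifold $U$ with a principal $\R_+$-bundle $\pi\colon\widehat U\to U$, and an equivariant atlas on $\widehat U$ with values in open cones of $\R^n\setminus0$ and conical transition maps. The sphere $S^d$ of rays in $\R^n$ is an example, with automorphism group $P_n$. A \emph{norm} on $U$ is a positive conical function on $\widehat U$. Its unit level makes $U$ a PL manifold, and PL embeddings of unit levels extend uniquely to conical embeddings. Any two norms are linear on the cones of a common triangulation, and the two unit levels are then isomorphic simplicial complexes. So subpolyhedra and regular neighborhoods do not depend on the norm. We fix a norm on $S^d$.

Elements of $P_n$ do not act on $S^d$ by PL maps. To compare the two geometries, let $N$ be a PL $d$-manifold without boundary. A \emph{family of cross-sections} is a PL map $\phi\colon\Delta^p\times N\to\widehat U$ such that
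\begin{itemize}
\item each $\pi\phi_t\colon N\to U$ is an embedding, and
\item for a triangulation on which $\phi$ is linear in charts, $(\phi,\partial_1\phi,\dots,\partial_d\phi)$ is a positive frame at every point of each closed top-dimensional simplex. Here the $\partial_i$ are the derivatives along $N$.
\end{itemize}
These families form a simplicial set $\Sec(N,U)$. It is functorial for conical embeddings of $U$ and for PL families of embeddings of $N$. For a compact subpolyhedron $K\subset S^d$, we let $\Sec(K,U)$ and $\Emb(K,U)$ be the simplicial sets of germs along $K$. Restriction from an open regular neighborhood of $K$ to $K$ is a weak equivalence, since such a neighborhood can be compressed towards $K$.

\begin{lem}\label{straight}
For any norm on $U$, the inclusion $\Emb(K,U)\subset\Sec(K,U)$ is a weak equivalence. If $K\subset K'$, then the fiber of $\Sec(K',U)\to\Sec(K,U)$ over any vertex is weakly equivalent to the homotopy fiber.
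\end{lem}

\begin{proof}
Let $\phi$ be a family over a compact polyhedron $Q$, restricted to a compact neighborhood $V$ of $K$. Triangulate $[0,1]\times Q\times V$ so that $\phi$ and $\|\phi\|$ are linear on each simplex and the locus $\|\phi\|=1$ is a subcomplex. The radial homotopy $\phi/(1-s+s\|\phi\|)$ is smooth on each simplex. On a suitable fine subdivision, its secant approximation is $C^1$-close to it (\cite[Theorem 9.6]{Mu}). This approximation is PL, equals $\phi$ where $s=0$ or $\|\phi\|=1$, has norm one where $s=1$, and still satisfies the frame condition. Each of its slices projects to a map that is nondegenerate and orientation preserving on every top-dimensional cell, and is $C^0$-close to an embedding. Near $K$ such a map is open and of degree one, hence injective. This proves the first statement.

For the second, choose a norm that equals one on the given vertex. The deformation above is then stationary near $K$. So the statement reduces to the one for $\Emb$, which is isotopy extension.
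\end{proof}

Define
\[
\cF(K)=\colim_U\Sec(K,U),
\]
where $U$ runs over the category of conical $d$-manifolds and embeddings, and define $\cF(N)$ in the same way. A simplex of $\cF(K)$ is a family of cross-sections, up to shrinking $U$ around its image. These shrinkings form a cofiltered category, so the colimit is also the homotopy colimit. A single cross-section extends to a conical isomorphism onto its image, so $\cF(K)$ has only one vertex.

Let $\cF(K',K)$ be the fiber of $\cF(K')\to\cF(K)$. It consists of the families that are constant near $K$. Restriction gives an isomorphism
\begin{equation}\label{excision}
\cF(K_1\cup K_2,K_1)\xrightarrow{\ \cong\ }\cF(K_2,K_1\cap K_2).
\end{equation}
Indeed, the inverse glues a small neighborhood of $K_1$ in $S^d$ to a small neighborhood of the image of $K_2$, along a neighborhood of $K_1\cap K_2$.

Give $S^d$ the cell structure whose closed cells are the hemispheres $D^k_\pm$. Put
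\[
X=\cF(\mathrm{pt}),\qquad\oBP n=\cF(S^d)=\Sec(S^d,S^d)/P_n .
\]
Let $P_n^c\subset P_n$ consist of the elements that are the identity near $D^d_-$. By Lemma \ref{straight} and the Alexander trick, $\cF(S^d,D^d_-)$ is the quotient of a contractible space by a free action of $P^c_n$, so it is $\B P_n^c$.

The restriction maps between the spaces $\cF(D^k_\pm)$ are weak equivalences. So this diagram defines a fibration $\cX\to S^d$ with fiber $X$. Its homotopy limit $Y$ is the space of sections of $\cX$.

\begin{thm}\label{MT}
The space $X$ is $d$-connected, and the maps $\oBP n\to Y$ and $\B P_n^c\to\Omega^dX$ are homology equivalences.
\end{thm}

For $d=1$, compare \cite{GS,Gr92}. Let $\cH(K',K)$ be the homotopy fiber of $\cF(K')\to\cF(K)$.

\begin{lem}\label{fibration}
The map $\cF(K',K)\to\cH(K',K)$ is a homology equivalence.
\end{lem}

\begin{proof}
We may assume that $K$ is neither empty nor $S^d$. Let $W$ be a regular neighborhood of $K'$, and let $V_1\subset\inte V_2$ be regular neighborhoods of $K$ in $\inte W$.

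\emph{Step 1. The inclusion $\cF(W,V_2)\subset\cF(W,V_1)$ is a homology equivalence.} A cycle in $\cF(W,V_1)$ is constant on a slightly larger regular neighborhood $V_1'$. Precomposing with an isotopy that is fixed near $V_1$ and carries $V_2$ to $V_1'$ moves the cycle into $\cF(W,V_2)$. This proves surjectivity.

A cycle in $\cF(W,V_2)$ lies in $\cF(W,V_3)$ for a slightly larger $V_3$. Choose a PL homeomorphism $h$ supported in $\inte V_3$ with $h(V_1)=V_2$. Precomposition with $h$ is an isomorphism $\cF(W,V_2)\to\cF(W,V_1)$. It is the identity on $\cF(W,V_3)$: if $\phi_t=f$ near $V_3$, then $\phi_th=(fhf^{-1})\phi_t$, and $fhf^{-1}$ extends to a conical automorphism of $U$. So the inclusion agrees with an isomorphism on the given cycle. This proves injectivity.

\emph{Step 2. A resolution.} Let $M$ be a compact codimension zero submanifold of a conical manifold, taken together with the germ of its neighborhood. Let $\Reg(M)\subset\Sec(K,\inte M)$ be the union of the components containing a cross-section for which $M$ is a regular neighborhood of the image of $K$. For any norm, Lemma \ref{straight} identifies it with the space of embeddings having this property.

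Let $\cJ$ be the category of pairs $(M,e)$, with $e\colon\Delta^q\to\Reg(M)$. A morphism $(M,e)\to(M',e')$ consists of the germ of a conical embedding $g$, such that $M'$ is $g(M)$ or a regular neighborhood of it, and a simplicial operator taking $ge$ to $e'$. Define a contravariant functor on $\cJ$ by
\[
\Psi(M,e)=\hocolim_{M\to U}\ \Delta^q\times^h_{\Sec(K,U)}\Sec(K',U).
\]
The regular neighborhoods of an embedded copy of $K$ form a cofiltered poset. So by Lemma \ref{straight} and (A), for each $U$ the map
\[
\hocolim_{M\subset U}\Reg(M)\to\Sec(K,U)
\]
is a weak equivalence. Interchanging homotopy colimits gives $\hocolim\Psi\simeq\cF(K')$. When $K'=K$, the values of $\Psi$ are contractible, since the category of germs $M\to U$ is cofiltered. Hence $\cF(K')\to\cF(K)$ is identified with the projection $\hocolim\Psi\to\B\cJ$.

\emph{Step 3.} Simplicial operators induce weak equivalences on $\Psi$. Given a morphism of $\cJ$, we may therefore choose a norm near $M'$ and move $e$ to a single embedding. By the uniqueness of regular neighborhoods, the morphism is then an isomorphism or an inclusion $V_1\subset V_2$ as above, with $e$ the inclusion of $K$. The restrictions from $V_i$ to $K$ and from $W$ to $K'$ are weak equivalences on $\Sec(-,U)$. So Lemma \ref{straight} gives $\Psi(V_i,e)\simeq\cF(W,V_i)$.

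By Step 1 and (B), the map $\cF(W,V_i)\to\cH(K',K)$ is a homology equivalence. The lemma follows, since $\cF(K',K)$ is the filtered colimit of these spaces as $W$ and $V_i$ shrink.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
By Lemma \ref{fibration}, every $\cH(K',K)$ is connected. Together with \eqref{excision}, the lemma shows that
\[
r_k\colon\cH(S^k,D^k_-)\to\cH(D^k_+,S^{k-1})
\]
is a homology equivalence for $k\le d$. For $k<d$ the map $\cF(D^{k+1}_+)\to\cF(D^k_-)$ is a weak equivalence, so
\[
\cH(D^{k+1}_+,S^k)\simeq\Omega\,\cH(S^k,D^k_-).
\]
Thus for $k<d$ the source of $r_k$ is simply connected. Its target is a loop space if $k\geq1$. If $k=0$, the target is $X$, which is a retract of the source by \eqref{excision}. In both cases $r_k$ is a weak equivalence.

By induction, $\cH(D^k_+,S^{k-1})\simeq\Omega^kX$ for $k\le d$. These spaces are connected, so $X$ is $d$-connected, and $r_d$ gives the statement about $P_n^c$. Moreover, the map
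\[
\cF(S^k)\to\cF(D^k_-)\times^h_{\cF(S^{k-1})}\cF(D^k_+)
\]
is a weak equivalence for $k<d$ and a homology equivalence for $k=d$. The iterated homotopy pullback is $Y$.
\end{proof}

\subsection{The sphere bundle of a PL foliation}

\begin{prop}\label{pushout}
There is a map $\lambda\colon\B\cK\to\B\PL^+(S^d)$ with $j\circ\lambda\simeq\nu|_{\B\cK}$. Its homotopy fiber $F$ is the homotopy pushout of
\[
\oBP n\xleftarrow{\ \mathrm{pr}\ }\oBP n\times S^d\xrightarrow{\ \mathrm{ev}\ }\cX .
\]
The restriction of $\lambda$ to $\B P_n$ has homotopy fiber $\oBP n$, and its restriction to $\B\PL^{+,\delta}(S^d)$ is the natural map.
\end{prop}

\begin{proof}
Let $\cL$ be the simplicial category with objects $\R^d$ and $S^d$ and morphism spaces $\Emb$. We regard it as an $\infty$-category. By the Alexander trick, $\Emb(-,S^d)$ takes all morphisms of $\cL$ to equivalences. It follows that $\B\cL\simeq\B\PL^+(S^d)$, and that $\cL_{/S^d}\to\cL$ is a model for the path fibration.

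For $M\in\cK$, let $U_M$ be the conical manifold of rays in $\inte M$. By Lemma \ref{straight}, the presheaf $\Sec(-,U_M)$ on $\cL$ is representable. This defines a functor $\rho\colon\cK\to\cL$, and we put $\lambda=\B\rho$. On $\B P_n$ this map classifies the $\PL^+(S^d)$-torsor $\Sec(S^d,S^d)$, which gives the last sentence of the proposition.

To compare with $\nu$, let $\cL'$ be the simplicial category of embeddings between the pairs $(\R^n,\R^d)$ and $(\R^n,S^d)$. By the uniqueness of collars and the Alexander trick, $\cL'\to\cL$ is an equivalence. The map $j$ is induced by the functor $u\colon\cL'\to\Emb(\R^n,\R^n)$ that forgets the hypersurface.

Let $\Sec'(N,M)$ consist of the families of embeddings $\R^n\to\inte M$ whose restriction to $N$ is a family of cross-sections of $U_M$. A family of cross-sections has a PL bicollar near any compact set, namely a secant approximation of $(x,r)\mapsto r\phi_t(x)$. So isotopy extension applies to it. The same two facts then show that $\Sec'(N,M)\to\Sec(N,U_M)$ is a weak equivalence. The inclusion $\Sec'(N,M)\subset\Emb(\R^n,\inte M)$ is natural in both variables. By the Yoneda lemma it gives a natural transformation $u\rho(M)\to\inte M$, hence a homotopy $j\lambda\simeq\nu$.

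It remains to compute the fiber. For $N\in\cL$, the map
\[
\hocolim_{M\in\cK}\Sec(N,U_M)\to\cF(N)
\]
is a weak equivalence. For $N=S^d$ this is clear. For $N=\R^d$, pass to germs at a point and apply (A) to each $U$: among the embeddings $U_M\to U$, those whose image contains a given point form a cofiltered category. A representable presheaf has contractible colimit. So, interchanging colimits, $\lambda$ is the projection $\hocolim_{\cL^{\mathrm{op}}}\cF\to\B\cL$. Therefore $F$ is the homotopy colimit of $\cF$ over $(\cL_{/S^d})^{\mathrm{op}}$.

The category $\cL_{/S^d}$ is obtained by adding a terminal object to the $\infty$-groupoid of discs in $S^d$, which is equivalent to $S^d$. Taking open regular neighborhoods maps the poset of hemispheres to this groupoid by a weak equivalence. So the homotopy colimit is the stated pushout.
\end{proof}

The next lemma is the cancellation mentioned at the beginning of this section.

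\begin{lem}\label{double}
Suppose that $\widetilde H_i(\oBP n)=0$ for $i\le c$, where $c\geq0$. Then $X$ is $(d+c)$-connected and $F$ is $(d+2c+2)$-connected. If in addition $H_{c+1}(\oBP n;\Q)$ has dimension at least two, then $H_{d+2c+3}(F;\Q)\neq0$.
\end{lem}

\begin{proof}
Since $X$ is $d$-connected, $\cX$ has a section, which we fix. Consider the fibration $\Omega^dX\to Y\to X$. When $d=1$ it splits, because $\cX$ is then trivial, the monoid $\Emb(\R,\R)$ being contractible. Hence for every $d$, if $X$ is $(d+i)$-connected, then $Y$ is $i$-connected and
\[
\pi_{d+i+1}(X)\cong\pi_{i+1}(\Omega^dX)\cong H_{i+1}(Y).
\]
By Theorem \ref{MT} and induction, $X$ is $(d+c)$-connected.

The space $F$ is simply connected by van Kampen's theorem. To compute its homology we may replace $\oBP n$ by $Y$ in the pushout. The cofiber of $\cX\to F$ becomes $Y_+\wedge S^{d+1}$. After cancelling $H_0(Y)$ against the fixed section, we get an exact sequence
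\[
\cdots\to\widetilde H_{i+d+1}(F)\to\widetilde H_i(Y)\xrightarrow{\ \alpha\ }H_{i+d}(\cX,S^d)\to\widetilde H_{i+d}(F)\to\cdots,
\]
where $\alpha(y)=\mathrm{ev}_*(y\times[S^d])$.

Choose a disc $D\subset S^d$, and regard $\Omega^dX$ as the space of sections that agree with the fixed one outside $D$. Let $\cX_0$ be the union of $\cX|_D$ and the fixed section. The formula for $\alpha$ maps the exact sequence of the pair $(Y,\Omega^dX)$ to that of the triple $(\cX,\cX_0,S^d)$. The other two maps in this ladder are
\[
\widetilde H_i(\Omega^dX)\to\widetilde H_{i+d}(X)\quad\text{and}\quad H_i(Y,\Omega^dX)\to H_{i+d}(\cX,\cX_0)\cong\widetilde H_i(X).
\]
The first is the iterated homology suspension, and the second is induced by evaluation at a point outside $D$. Since $\Omega^dX$ is $c$-connected, both are isomorphisms for $i\le2c+1$ and surjections for $i=2c+2$. This is Freudenthal's theorem for the first map and the Serre exact sequence for the second. By the five lemma the same holds for $\alpha$. So $F$ is $(d+2c+2)$-connected.

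For the last statement, choose $u,v\in\pi_{c+1}(\Omega^dX)$ that are independent in $H_{c+1}(Y;\Q)$. Their Pontryagin product is nonzero in $H_{2c+2}(Y;\Q)$, since it is detected by the cup product of dual classes. Homology suspension kills products, so it lies in the kernel of $\alpha$.
\end{proof}

\begin{proof}[Proof of the first statement of Theorem \ref{lift}]
Lemma \ref{double} applies with $c=0$, so $F$ is $(n+1)$-connected. In particular $\B\cK$ is simply connected. So is $\BGa n$, and therefore the map in Theorem \ref{cone} is a weak equivalence. The statement now follows from Proposition \ref{pushout}.
\end{proof}

Write $\PL_m=\PL(\R^m)$. We have obtained a fibration sequence
\begin{equation}\label{seq}
F\to\oBG n\to\PL_n/\PL(S^d),
\end{equation}
whose base is therefore $n$-connected. Smoothing theory (\cite{BL}), which holds in all dimensions in the PL category, gives
\[
C(D^d)\simeq\Omega^{d+1}\hofib(\PL_d/O_d\to\PL_n/O_n).
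\]
This homotopy fiber is also that of $O_n/O_d\to\PL_n/\PL_d$. Since $O_n/O_d=S^d\simeq\PL(S^d)/\PL_d$, we get
\begin{equation}\label{smoothing}
\Omega^{n+1}\bigl(\PL_n/\PL(S^d)\bigr)\simeq C(D^{n-1}).
\end{equation}
The space $C(D^m)$ is contractible for $m\le2$ by the theorems of Smale and Hatcher (\cite{Hat}), and connected for $m\geq5$ by Cerf's theorem (\cite{Ce}). This proves the following.

\begin{cor}\label{first}
For $n\geq 2$, we have $\pi_{n+1}(\oBG n)\cong\pi_0C(D^{n-1})$, and $\pi_{n+2}(\oBG n)$ surjects onto $\pi_1C(D^{n-1})$. The space $\oBG n$ is $(n+1)$-connected if $n\neq4,5$. For $n\le3$ we have $\oBG n\simeq F$.
\end{cor}

\subsection{The homology of $P_n$ in low degrees}

Let $T$ be a triangulation of $S^d$ by simplicial cones and let $v$ be a vertex. For $a>0$, the \emph{vertex scaling} $s^{T,v}_a\in P_n$ is linear on each cone, multiplies the ray $v$ by $a$, and fixes the other vertices. For fixed $T$ these elements generate an abelian group, the \emph{torus} of $T$. It acts simply transitively on the norms that are linear on $T$. So $P_n$ acts transitively on the set of all norms. The stabilizer of our fixed norm is $L=\PL^{+,\delta}(S^d)$.

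The cone on the star of $v$ is the product of the ray $v$ with the cone on the link, and the complement of the star is a ball. Hence each one-parameter group $s^{T,v}$ is conjugate in $P_n$ to the standard one,
\[
s_a(t,y)=\begin{cases}(at,y)&t\geq0,\\(t,y)&t\le0,\end{cases}\qquad(t,y)\in\R\times\R^d.
\]

\begin{lem}\label{H1}
If $n\neq5,6$, then $H_1(\oBP n)=0$, and the groups $P_n$ and $P_n^c$ are perfect.
\end{lem}

\begin{proof}
Let $T'$ be obtained from $T$ by subdividing an edge $uv$ at $w$. Then
\[
s_a^{T,u}s_a^{T,v}=s_a^{T',u}s_a^{T',v}s_a^{T',w}.
\]
All five elements are conjugate, so their class in $H_1(P_n)$ is zero. Since $P_n$ is generated by $L$ and the vertex scalings, $H_1(L)\to H_1(P_n)$ is onto.

By Corollary \ref{first}, or by Greenberg's theorem if $d=1$, the space $\oBG d$ is $(d+1)$-connected. So (C) shows that $L$ is perfect and that $H_2(L)\to H_2(\B\PL^+(S^d))$ is onto. Hence $P_n$ is perfect, and the exact sequence
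\[
H_2(P_n)\to H_2(\B\PL^+(S^d))\to H_1(\oBP n)\to H_1(P_n)
\]
gives $H_1(\oBP n)=0$. By Lemma \ref{double}, $X$ is $(d+1)$-connected. So $P_n^c$ is perfect by Theorem \ref{MT}.
\end{proof}

For $n=2$ this recovers Nariman's theorem that $X$ is $2$-connected, without using algebraic $K$-theory. In codimension $3$ we need one more degree.

\begin{prop}\label{H2}
We have $H_2(\oBP3)=0$.
\end{prop}

\begin{lem}\label{halfspace}
The group $Z$ of conical automorphisms of $\bH^3$ is perfect.
\end{lem}

\begin{proof}
Let $Z_1$ be the subgroup fixing the boundary plane. Let $Z_2$ consist of the elements that are the identity near all but finitely many boundary rays, and $Z_3$ of those that are the identity near all of them. The group $Z_3\cong P_3^c$ is perfect, and so is $Z/Z_1\cong P_2$.

The germ of an element of $Z_2$ at a boundary ray has the form $(r,x)\mapsto(r+\phi(x),\psi(x))$, where $x\in\bH^2$, $\psi\in P_2^c$, and $\phi$ is a conical function vanishing near $\partial\bH^2$. These germs form a perfect group, since $P_2^c$ is perfect and some $\psi$ is dilation by $2$ on the support of any given $\phi$. A conical embedding of a collar of the boundary extends over the disc by coning. So $Z_2/Z_3$ is the direct sum of these groups of germs, and $Z_2$ is perfect.

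At a generic boundary ray, an element of $Z_1$ is a linear map $(t,y)\mapsto(at,y+tb)$. Thus $Z_1/Z_2$ is a group of step functions on $S^1$ with values in $\R^2\rtimes\R_+$. All step functions occur, as one sees by moving the interior vertex of a triangle with one edge on the boundary. The abelianization of $Z_1/Z_2$ is the group of step functions with values in $\R_+$. Its coinvariants under $P_2$ vanish, because an arc is the union of two arcs equivalent to it. So $H_1(Z)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{H2}]
By (C) and the $4$-connectivity of $\oBG2$, which follows from Lemmas \ref{double} and \ref{H1}, we have $H_2(L)\cong H_2(\B\mathrm{SO}(3))$. We also have an exact sequence
\[
0=H_3(\B\mathrm{SO}(3))\to H_2(\oBP3)\to H_2(P_3)\to H_2(\B\mathrm{SO}(3)).
\]
So it is enough to show that $H_2(L)\to H_2(P_3)$ is onto. Equivalently, we must show that a central extension $\widetilde P$ of $P_3$ by $A=\Q/\Z$ splits if it splits over $L$.

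\emph{Step 1. Lifting the tori.} An element commuting with all the $s_a$ preserves the two half-spaces, and on the upper one it has the form $(t,y)\mapsto(bt,h(y))$. So the centralizer of the group $\{s_a\}$ is the product of the dilations and a copy of $Z$. Lifts of elements of $Z$ commute with lifts of $s_a$, because $Z$ is perfect. Lifts of dilations are central, because $P_3$ is perfect. Hence the preimage of $\{s_a\}$ is central in the preimage of its centralizer. In particular it is abelian, and since $A$ is divisible we can choose a homomorphic lift of $\{s_a\}$. Conjugation now gives well-defined lifts of all the groups $s^{T,v}$. For fixed $T$ they commute, so they define a lift of the torus of $T$.

The set $\widetilde P/L$ is a principal $A$-bundle over the set of norms. If $\mu$ and $\mu'$ are norms linear on $T$, the lifted torus gives an isomorphism $\tau_T(\mu,\mu')$ from the fiber over $\mu$ to the fiber over $\mu'$. These isomorphisms are compatible with composition and with the action of $\widetilde P$. We will correct them so that they do not depend on $T$. They then give an invariant flat connection on the bundle. The action of $\widetilde P$ on its flat sections is a retraction $\widetilde P\to A$, which splits the extension.

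\emph{Step 2. Subdividing an edge.} For a subdivision $T'$ of $T$, put $\beta_{T,T'}=\tau_{T'}-\tau_T$. This is an $A$-valued additive cocycle on pairs of norms linear on $T$. Suppose that $T'$ is the stellar subdivision of an edge. Choose vectors $u,v$ on its vertices so that the new vertex is $w=u+v$. We claim that
\[
\beta_{T,T'}(\mu,\mu')=f(\mu'(u),\mu'(v))-f(\mu(u),\mu(v))
\]
for a function $f\colon\R_+^2\to A$ that does not depend on $T$ or on the edge.

Change the norm at one vertex at a time. At a vertex other than $u$ and $v$, the scalings for $T$ and $T'$ coincide, so $\beta=0$. A change at $u$ involves only $s^{T,u}$, $s^{T',u}$ and $s^{T',w}$. Consider two such configurations with the same values of $\mu(u)$, $\mu(v)$ and $\mu'(u)$. Choose a PL homeomorphism between the unit levels of the two links of $u$ that matches the points $v$ and is linear on the two edges containing $v$. Extend it linearly over the stars, and then over the complementary discs, preserving the norms $\mu$. The resulting element of $P_3$ carries the three scalings and the two norms of one configuration to those of the other. So the two values of $\beta$ agree. The same holds for a change at $v$, and the claim follows.

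We may rescale $u$ and $v$ simultaneously. Hence $f(ax,ay)-f(x,y)=\kappa(a)$ is independent of $(x,y)$, and $\kappa\colon\R_+\to A$ is a homomorphism.

\emph{Step 3. Subdividing a triangle.} Let $T_p$ be the stellar subdivision of a triangle at $p=u+v+z$, and put $w=u+v$. Subdividing first at $p$ and then at $w$ gives the same triangulation as subdividing first at $w$ and then at $p$. In the second order, $p=w+z$ subdivides an edge. By Step 2 the two subdivisions at $w$ contribute equally. So $\beta_{T,T_p}$ is the coboundary of the function $f(a+b,c)$, where $(a,b,c)=(\mu(u),\mu(v),\mu(z))$.

By symmetry, $f(a+b,c)-f(a+c,b)$ is constant, and it vanishes when $b=c$. Hence $f(x,y)$ depends only on $x+y$, and it equals $\kappa(x+y)$ up to a constant. Thus, for any stellar subdivision with new vertex $w$, we have $\beta(\mu,\mu')=\kappa(\mu'(w)/\mu(w))$. Replace $\tau_T(\mu,\mu')$ by
\[
\tau_T(\mu,\mu')-\sum_{v\in T}\kappa\bigl(\mu'(v)/\mu(v)\bigr),
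\]
where the sum is over the vertices. Then $\beta$ vanishes for all stellar subdivisions.

Finally, let $T'$ be any subdivision of $T$. Stellar subdivisions of $T$ produce a triangulation with the same vertices as $T'$. Any two triangulations of a finite planar point set are related by flips of diagonals (\cite{La}), and we apply this in each triangle of $T$. A flip is a stellar subdivision followed by the inverse of one. So $\beta_{T,T'}=0$. As any two triangulations have a common subdivision, $\tau_T$ is independent of $T$.
\end{proof}

The next degree is detected by a variant of the discrete Godbillon--Vey cocycle of Ghys and Sergiescu (\cite{GS}).

\begin{lem}\label{GV}
For $n=2,3$, the vector space $H_n(\oBP n;\Q)$ is infinite dimensional.
\end{lem}

\begin{proof}
For $g\in P_n$, let $r_g(x)=\log(\|gx\|/\|x\|)$ and $\ell_g=\log\det Dg$. These are $1$-cocycles, with values in the functions and the step functions on $S^d$ respectively. If $d=1$, let $\omega_x(\ell)$ be the jump of $\ell$ at $x$. If $d=2$, let
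\[
\omega_x(\ell,\ell')=\sum_i(\ell_i\ell'_{i+1}-\ell_{i+1}\ell'_i),
\]
where $\ell_i$ and $\ell'_i$ are the values on the sectors around $x$ in cyclic order. This is unchanged by subdivision and vanishes for all but finitely many $x$. The multilinear form $\sum_xr(x)\,\omega_x$ is $P_n$-invariant. Applying it to the cup product $r\cup\ell^{\cup d}$ gives a class $\theta\in H^n(P_n;\R)$.

Let $T$ be the triangulation by coordinate orthants, and let $v_1,\dots,v_n$ be the vertices of one orthant. For the scaling at $v_i$ by $e^{a_i}$, the function $r$ equals $a_i$ at $v_i$ and vanishes at the other vertices, and $\ell$ is $a_i$ times the indicator function of the star of $v_i$. These $n$ commuting elements define a class in $H_n(P_n)$. Up to sign, the value of $\theta$ on it is $2a_1a_2$ for $n=2$ and $12a_1a_2a_3$ for $n=3$. So $H_n(P_n;\Z)$ surjects onto $\R$.

The space $\B\PL^+(S^d)\simeq\B\mathrm{SO}(n)$ has finite type, and $\oBP n$ has no reduced homology below degree $n$. So the lemma follows from the Serre spectral sequence.
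\end{proof}

\begin{proof}[End of the proof of Theorem \ref{lift}]
For $n\neq5,6$, apply Lemma \ref{double} with $c=1$, using Lemma \ref{H1}. It shows that $F$ is $(n+3)$-connected. For $n=3$, apply it with $c=2$, using Proposition \ref{H2}. So $F$ is $(3n-1)$-connected for $n=2,3$.
\end{proof}

\begin{rem}
For $n\neq5,6$, it follows from \eqref{seq} and \eqref{smoothing} that $\pi_{n+1+i}(\oBG n)\cong\pi_iC(D^{n-1})$ for $0\le i\le2$.
\end{rem}

\subsection{Pseudoisotopies and the connectivity of $\oBG n$}

The last ingredient concerns only smooth manifolds. For large $m$ it is well known. We include a version of Hatcher's construction (see \cite{Ig}) that works for all $m\geq 5$.

\begin{prop}\label{pi1}
The group $\pi_1C(D^m)$ is nonzero for all $m\geq3$. For $m=3,4$ it is rationally nonzero.
\end{prop}

\begin{proof}
Watanabe (\cite{Wa}) proved that $\pi_2\B\Diff_\partial(D^4)\otimes\Q\neq0$, and $C(D^3)\simeq\Diff_\partial(D^4)$. Botvinnik and Watanabe (\cite[Section 1.1]{BoW}) proved that $\pi_2\B C(D^4)\otimes\Q\neq0$.

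Let $m\geq5$. Attach a trivial $2$-handle to $D^m\times I$. The new upper boundary contains $S^2\times D^{m-2}$, which meets the belt sphere in $\{x_0\}\times D^{m-2}$. For a smooth map $g\colon S^2\to S^2$ of degree one, the graph $x\mapsto(g(x),x/2)$ is an embedding of $S^2$ in $S^2\times D^3\subset S^2\times D^{m-2}$. Its normal bundle is $g^*(TS^2\oplus\R)\oplus\R^{m-5}$, which is canonically trivial. Attach a $3$-handle $h_g$ along it. For $g=\mathrm{id}$ the two handles cancel. Let $\{g_t\}_{t\in S^2}$ be a family, based at the identity, that represents the generator of $\pi_2(\Omega^2S^2)=\pi_4(S^2)$. Its stable class is $\eta^2$. We obtain a bundle $W$ of trivial $h$-cobordisms over $S^2$, and so an element of $\pi_1C(D^m)$.

Suppose that this element is zero. Attach to $W$ a further $3$-handle $h'$ along $S^2\times0$, and call the result $V$. Since $h'$ cancels the $2$-handle, $V$ is a trivial disc bundle with the handles $h_{g_t}$ attached. By assumption, it is also a trivial disc bundle with $h'$ attached. Multiply by a disc of large dimension. Both families of framed attaching spheres then become null-homotopic, because $\pi_2\mathrm{Map}(S^2,O)=\pi_2O\oplus\pi_4O=0$. This gives two smooth trivializations of $V$.

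The fiber of $V$ is homotopy equivalent to $S^2\cup_{g_t}e^3\cup_{\mathrm{id}}e^3\simeq S^3$. On the level of homotopy types, the two trivializations are the collapses onto the two $3$-cells. So they differ by the suspension of $g_t$, up to a reflection. Clutching gives a smooth bundle of compact manifolds over $S^3$ whose underlying spherical fibration is $\eta^2\in\pi_3\B SG$.

Let $\xi\in\pi_3A(*)$ be the image of this class in Waldhausen's $K$-theory of a point. Up to sign, $\xi$ is the $A$-theory Euler characteristic of the bundle. As the bundle is smooth, $\xi$ is the image of a class $y\in\pi_3^s$ (\cite[Theorem 8.5]{DWW}). The trace $A(*)\to QS^0$ is a retraction, and the composite $\pi_3\B SG\to\pi_3A(*)\to\pi_3^s$ is multiplication by $\eta$ (\cite{BW}). So $y=\eta^3\neq0$. But $\xi$ maps to zero in $K_3(\Z)$, since it comes from $\B SG$, whereas $\pi_3^s\to K_3(\Z)$ is injective (\cite{Qu}). This is a contradiction.
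\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $n=2,3$ we have $\oBG n\simeq F$ by Corollary \ref{first}, and we have seen that $F$ is $(3n-1)$-connected. Lemma \ref{double} with $c=n-1$, together with Lemma \ref{GV}, gives $H_{3n}(F;\Q)\neq0$. This proves (1). Part (2) and the statement for $n\geq6$ follow from Corollary \ref{first} and Proposition \ref{pi1}. Since $n+2\le2n$, Conjecture \ref{HT} fails for all $n\geq4$.
\end{proof}

\begin{quest}
What is the exact connectivity of $\lambda$ for $n\geq4$? Is it $12$ when $n=4$?
\end{quest}

\subsection{PL homeomorphism groups made discrete}\label{discrete}

If $\oBG n$ is $k$-connected, then by obstruction theory the space of sections in (C) is $(k-n)$-connected. For the disc, the group $\PL(D^n,\partial)$ is contractible, so (C) says that
\begin{equation}\label{disc}
H_*(\PL^\delta(D^n,\partial);\Z)\cong H_*(\Omega^n\oBG n;\Z).
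\end{equation}

\begin{proof}[Proof of Theorem \ref{simple}]
If $n\neq4,5$, then $\oBG n$ is $(n+1)$-connected. So the homotopy fiber in (C) has trivial first homology. This fiber is also the homotopy fiber of $\B\PL_0^\delta(M,\partial)\to\B\PL_0(M,\partial)$, whose target is simply connected. Hence $\PL^\delta_0(M,\partial)$ is perfect, and it is simple by Epstein's theorem. For the disc, \eqref{disc} and Corollary \ref{first} give $H_1\cong\pi_{n+1}(\oBG n)\cong\pi_0C(D^{n-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homology}]
For $n=2,3$, the homotopy fiber in (C) has no reduced homology below degree $2n$, which gives the first statement. By \eqref{disc} and the Hurewicz theorem, $H_{2n}(\PL^\delta(D^n,\partial))\cong\pi_{3n}(\oBG n)\neq0$.

For $n\geq6$ the same argument gives $H_2(\PL^\delta(D^n,\partial))\cong\pi_{n+2}(\oBG n)\neq0$. For $n=4,5$ the group $\pi_{n+2}(\oBG n)$ is rationally nonzero, and the rational Hurewicz map of a loop space is injective.
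\end{proof}

\end{document}
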